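\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\I}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{On one-step replica symmetry breaking in the $K$-sat model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for all large $K$, the free energy of the $K$-sat model with $N$ variables and $\alpha N$ clauses is given by the one-step replica symmetry breaking formula at every positive temperature and every density $\alpha\le 2^{(1+c)K}$, where $c>0$ is an absolute constant. This range contains the whole satisfiable phase and extends beyond the satisfiability threshold by a factor exponential in $K$. In the same range, the limiting smallest number of unsatisfied clauses per variable is given by the survey propagation variational formula of M\'ezard and Zecchina.
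\end{abstract}

\section{Introduction}

Fix $K\ge 3$ and $\alpha>0$. A random $K$-sat formula on $N$ variables has a Poisson number of clauses with mean $\alpha N$. Each clause is the disjunction of $K$ literals, drawn independently and uniformly from the $2N$ possible ones. For $\sigma\in\{-1,+1\}^N$, let $U(\sigma)$ be the number of clauses violated by $\sigma$. The free energy at inverse temperature $\beta>0$ and the ground state energy are
$$
F(\alpha,\beta)=\lim_{N\to\infty}\frac1N\,\e\log\sum_\sigma e^{-\beta U(\sigma)},
\qquad
e(\alpha)=\lim_{N\to\infty}\frac1N\,\e\min_\sigma U(\sigma).
$$

M\'ezard and Parisi \cite{MP} proposed that $F$ is an infimum over hierarchical trial states with any number of steps of replica symmetry breaking. This was recently proved by Panchenko \cite{P26}, and for even $K$ in \cite{OAI}; a zero temperature version appears in \cite{P26b}. The general formula does not say how many steps are needed. The concrete predictions of the physicists rest on the further claim that \emph{one} step is enough in a wide range of parameters \cite{MZ,MPR,KMRSZ,MRS}.

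Here is what was known about this claim. The replica symmetric formula holds at high temperature or low density \cite{T01,MS}, and replica symmetry fails at low temperature near the satisfiability threshold \cite{CMR}. Ding, Sly and Sun \cite{DSS} proved the one-step prediction for the location of the threshold when $K$ is large, and it is an upper bound for all $K$ \cite{AV}. The one-step formula for the number of solutions is known for the more symmetric random regular NAE-sat model \cite{SSZ}. Above the threshold, Achlioptas, Naor and Peres \cite{ANP} located the density at which $e(\alpha)$ reaches a given level up to a relative error exponentially small in $K$, and Panchenko \cite{P16} found the first two terms of $e(\alpha)$ as $\alpha\to\infty$. To our knowledge, the one-step formula for the $K$-sat model had not been proved for $F$ at any point where replica symmetry fails, nor for $e(\alpha)$ at any density where $e(\alpha)>0$.

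To state the formula, let $b=1-e^{-\beta}$ and $\eta(h)=1/(1+e^{-h})$. We think of $\eta(h)$ as the probability that a literal with field $h\in[-\infty,\infty]$ is false. A clause with input fields $h_1,\ldots,h_j$ has the weight
$$
f(h_1,\ldots,h_j)=1-b\,\eta(h_1)\cdots\eta(h_j).
$$
Let $d_+$ and $d_-$ be independent Poisson random variables with mean $K\alpha/2$, and set
\begin{equation}\label{Z}
Z_\pm=\prod_{k\le d_\pm}f(h^\pm_{k,1},\ldots,h^\pm_{k,K-1}),\qquad Z_c=f(h_1,\ldots,h_K).
\end{equation}
A \emph{survey} is a random probability measure $\pi$ on $[-\infty,\infty]$ whose law is invariant under $h\mapsto-h$. Give each field in (\ref{Z}) its own independent copy of $\pi$, and let $\e'$ integrate the fields against these copies. For $0<\zeta\le1$, define
$$
\PP_1(\zeta,\pi)=\frac1\zeta\,\e\log\e'(Z_++Z_-)^\zeta-\frac{(K-1)\alpha}{\zeta}\,\e\log\e' Z_c^\zeta .
$$
When $\pi$ is a random point mass, this is the replica symmetric functional.

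\begin{theorem}\label{Th1}
Let $c=10^{-5}$. There is $K_0$ such that, for all $K\ge K_0$, $\alpha\le 2^{(1+c)K}$ and $0<\beta<\infty$,
$$
F(\alpha,\beta)=\inf_{\zeta,\pi}\PP_1(\zeta,\pi).
$$
\end{theorem}

At zero temperature the surveys reduce to pairs of numbers. Let $(p_+,p_-)$ be an exchangeable pair of nonnegative random variables with $p_++p_-\le1$, and let $p_j$ and $p^\pm_{k,j}$ be independent copies of $p_+$. Given these and $d_\pm$, let $W_\pm$ be a sum of $d_\pm$ independent Bernoulli variables with means $\prod_{j<K}p^\pm_{k,j}$, $k\le d_\pm$, and let $\e'$ average over these Bernoulli variables. For $y>0$, the functional of \cite{MZ} is
$$
\Phi(y,p)=-\frac1y\,\e\log\e' e^{-y\min(W_+,W_-)}+\frac{(K-1)\alpha}{y}\,\e\log\Bigl(1-(1-e^{-y})\prod_{j\le K}p_j\Bigr).
$$

\begin{theorem}\label{Th2}
For $K\ge K_0$ and $\alpha\le2^{(1+c)K}$, we have $e(\alpha)=\sup_{y,p}\Phi(y,p)$.
\end{theorem}

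The satisfiability threshold is close to $2^K\log2$, so both theorems reach far into the unsatisfiable phase. Some upper limit on $\alpha$ is expected, as we explain in Section \ref{SecC}.

The bounds $F\le\PP_1$ and $e\ge\Phi$ come from the interpolation of \cite{FL,PT}. For the reverse bounds we start from the formula of \cite{P26} and remove the superfluous steps. First moment estimates, which use \cite{ANP}, show that almost all levels of a nearly optimal hierarchy have overlap close to $0$ or close to $1$. The levels of each kind are then eliminated by a contraction argument. These two arguments correspond to the two instabilities studied heuristically in \cite{MPR}. An overlap gap was used in a similar way by Talagrand \cite{T00} for the $p$-spin model, and the comparison with a planted model and the peeling of a core are in the spirit of \cite{AC}. The main difficulty is that the reweighting in the cavity equation becomes arbitrarily strong as $\beta\to\infty$. We control it by an elementary domination inequality, Lemma \ref{Ltilt}(ii), which is uniform in $\beta$ and in the number of steps.

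\section{Proof of the main results}

Throughout, $K$ is large, and
$$
\lambda=\frac{\alpha}{2^K}\le2^{cK},\qquad\delta=2^{-10cK},\qquad L=2\beta+1+\log\frac1\delta,\qquad n=\lceil6e^{4\beta}\delta^{-2}\rceil .
$$
We write $C$ for absolute constants and $C_*$ for constants that may depend on $K,\alpha,\beta$.

\subsection*{The hierarchical formula and the cavity equation}

Let $0=\zeta_0<\zeta_1<\cdots<\zeta_r<\zeta_{r+1}=1$. A \emph{site} is a standard probability space with a filtration $\FF_0\subset\cdots\subset\FF_r$ and an $\FF_r$-measurable field $h\in[-\infty,\infty]$. Its states are defined by $S_r=h$ and $S_{l-1}=\mathrm{Law}(S_l\,|\,\FF_{l-1})$, and its \emph{law} $\mu$ is the law of $S_0$. We only consider symmetric laws, which are those unchanged by $h\mapsto-h$. They form a compact convex set in the iterated weak topology. Independent sites are placed on the product space with the product filtration, and $d_\pm$ are $\FF_0$-measurable.

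A \emph{weight} is a random variable $G>0$ such that $\log G$ is bounded given $\FF_0$, with an integrable bound. For a weight $G$, put
\begin{equation}\label{rec}
X_r=\log G,\qquad X_{l-1}=\frac1{\zeta_l}\log\e\bigl(e^{\zeta_lX_l}\,\big|\,\FF_{l-1}\bigr),\qquad\LL(G)=\e X_0 .
\end{equation}
When the fields in (\ref{Z}) come from independent sites with law $\mu$, define
$$
\PP(\mu)=\LL(Z_++Z_-)-(K-1)\alpha\,\LL(Z_c).
$$
The M\'ezard--Parisi formula \cite{P26} states that $F(\alpha,\beta)$ exists and
\begin{equation}\label{MPF}
F(\alpha,\beta)=\inf_{r,\zeta,\mu}\PP(\mu).
\end{equation}
(The random signs of the literals are absorbed in the symmetry of $\mu$.) Taking $r=1$ and using continuity at $\zeta=1$ gives $F\le\PP_1$.

The \emph{tilt} of $\p$ by $G$ is the probability measure $\p_G$ whose density on $\FF_l$ is
\begin{equation}\label{dens}
\prod_{j=1}^l e^{\zeta_j(X_j-X_{j-1})}=\exp\Bigl(\zeta_lX_l-\sum_{j<l}(\zeta_{j+1}-\zeta_j)X_j\Bigr).
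\end{equation}
It agrees with $\p$ on $\FF_0$ and does not change when $G$ is multiplied by a constant.

\begin{lemma}\label{Ltilt}
The following hold, also conditionally on $\FF_0$.
\begin{enumerate}
\item[(i)] Tilting by $G$ and then by $G'$ is the same as tilting by $GG'$, and $\LL(GG')-\LL(G)$ equals $\LL(G')$ computed under $\p_G$. If $G$ and $G'$ depend on disjoint families of independent sites, then $\LL(GG')=\LL(G)+\LL(G')$ and the families remain independent given $\FF_0$ under $\p_{GG'}$.
\item[(ii)] If $\max_iG_i\le G\le\sum_iG_i$, then $\p_G\le\sum_i\p_{G_i}$.
\item[(iii)] If $G\le1$, the total variation distance between $\p_G$ and $\p$ is at most $\e(1-G)$.
\item[(iv)] Let $l\le l'$, $\zeta=\zeta_{l+1}$ and $\zeta_{l'}\le\zeta+\eps$. Suppose that $G$ is $\FF_{l'}$-measurable and $\log G$ has oscillation at most $B$ given $\FF_0$. Then, given $\FF_l$, the density of $\p_G$ is $e^{O(\eps B)}G^\zeta/\e(G^\zeta|\FF_l)$, and $|X_l-\zeta^{-1}\log\e(G^\zeta|\FF_l)|\le\eps B^2$.
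\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from (\ref{rec}) by backward induction on $l$. For (ii), use (\ref{dens}) with $l=r$. Each $X_j$ with $j<r$ is increasing in $G$ and has a negative coefficient, while $G^{\zeta_r}\le\sum_iG_i^{\zeta_r}$. In (iii), all $X_j\le0$, so the density is at least $G^{\zeta_r}\ge G$. In (iv), the conditional density is $\exp(\zeta(\log G-X_l)+O(\eps B))$. Moreover, $X_l$ lies between the values of $s^{-1}\log\e(G^s|\FF_l)$ at $s=\zeta$ and $s=\zeta+\eps$, and this function of $s$ is $B^2$-Lipschitz.
\end{proof}

We will use standard properties of the Ruelle cascade $(v_\gamma)_{\gamma\in\mathbb N^r}$ with parameters $\zeta_1,\ldots,\zeta_r$; see \cite{BS} and \cite[Chapter 2]{Pbook}. Given a site, put $S_0$ at the root of the tree and draw the state of each vertex independently from the state of its parent. This gives fields $h^\gamma$ at the leaves, and $\LL(G)=\e\log\sum_\gamma v_\gamma G^\gamma$. Let $\gamma\wedge\gamma'$ be the depth of the last common ancestor. For samples $\gamma^1,\ldots,\gamma^j$ from $(v_\gamma)$, every tree shape has positive probability, and the law of the shape does not change if $v_\gamma$ is reweighted by $G^\gamma$. For $l\le l'$,
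\begin{equation}\label{shape}
\p\bigl(l\le\gamma^a\wedge\gamma^{a'}\le l'\mbox{ for all }a<a'\le j\bigr)=\prod_{i=1}^{j-1}\Bigl(\zeta_{l'+1}-\frac{\zeta_l}{i}\Bigr)\ge(\zeta_{l'+1}-\zeta_l)^{j-1}.
\end{equation}
The multi-overlap $\bar Q_j(\mu)=\e\prod_{a\le j}\eta(h^{\gamma^a})$ is a function of the shape. It is linear in $\mu$ and, by Jensen's inequality, at least $2^{-j}$. By the Stone--Weierstrass theorem, applied level by level, the multi-overlaps of all shapes determine $\mu$.

The \emph{cavity site} is the product space of all inputs of $Z_\pm$, tilted by $Z_++Z_-$, with the field $h=\log(Z_+/Z_-)$. Let $T\mu$ be its law, which is again symmetric.

\begin{lemma}\label{Lfix}
For fixed $r$ and $\zeta$, the functional $\PP$ has a minimizer, and every minimizer satisfies $T\mu=\mu$.
\end{lemma}

\begin{proof}
A minimizer exists by compactness and continuity. Let $B(\mu_1,\mu_2)$ be the value of $\LL(Z_c)$ when two inputs have laws $\mu_1,\mu_2$ and the other $K-2$ have law $\mu$. Expanding the logarithm in the cascade representation,
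$$
B(\mu_1,\mu_2)=-\sum_{j\ge1}\frac{b^j}{j}\,\e\bigl\la\bar Q_j(\mu_1)\bar Q_j(\mu_2)\bar Q_j(\mu)^{K-2}\bigr\ra,
$$
where $\la\cdot\ra$ averages over the samples. Adding a clause to $Z_\pm$ multiplies $Z_++Z_-$ by $f(\pm h,h_1,\ldots,h_{K-1})$, where $h$ is the cavity field. By Poisson differentiation and Lemma \ref{Ltilt}(i), the derivative of $\PP((1-s)\mu+s\nu)$ at $s=0$ is therefore $K(K-1)\alpha\,B(T\mu-\mu,\nu-\mu)$. For $\nu=T\mu$ it is negative unless all multi-overlaps of $T\mu$ and $\mu$ agree.
\end{proof}

From now on $\zeta_l=l/(r+1)$ and $\mu$ is a minimizer. Any trial state in (\ref{MPF}) can be approximated on this grid by moving its parameters slightly and inserting trivial levels. Hence $\PP(\mu)\to F$ as $r\to\infty$.

For a site, let $\p^t$ be the tilt by $e^t\eta(h)+\eta(-h)$, so that $\p^0=\p$. The tilt by $f(h)$ is $\p^{-\beta}$. On the inputs of a clause, call a product measure \emph{elementary} if at most one input has law $\p^{-\beta}$ and the others have law $\p$. Since $\max_jf(h_j)\le f(h_1,\ldots,h_{K-1})\le\sum_jf(h_j)$, Lemma \ref{Ltilt}(ii) shows that the tilt of a clause by its own weight is bounded by the sum of the $K$ elementary measures. For the cavity site, $\p^t$ is the tilt of the product measure by $e^tZ_++Z_-$. Writing $\p_\pm$ for the tilt by $Z_\pm$, we get
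\begin{equation}\label{dom}
\p^t\le\p_++\p_-\quad\mbox{for all }t.
\end{equation}
Under $\p_\pm$ the clauses are independent given $\FF_0$, and each is tilted by its own weight or not at all.

\subsection*{Samples from the Gibbs measure}

Let $\ZZ=\sum_\sigma e^{-\beta U(\sigma)}$ and $\Gamma(\sigma)=e^{-\beta U(\sigma)}/\ZZ$. Distances below are Hamming distances divided by $N$.

\begin{lemma}\label{LGibbs}
There is $\kappa=\kappa(K,\alpha,\beta)>0$ such that, with probability tending to one over the formula, the following hold with $\Gamma^{\otimes n}$-probability at least $1-e^{-\kappa N}$.
\begin{enumerate}
\item[(a)] No two of $\sigma^1,\ldots,\sigma^n$ are at a distance in $[\delta,1/2-\delta]$.
\item[(b)] If all of them are within distance $\delta$ of $\sigma^1$, then they all agree on at least $(1-2\delta)N$ coordinates.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I(y)=1-(1+y)e^{-y}$. Theorem 1 of \cite{ANP} says that, for some $\delta_K=O(K2^{-K/2})$ and all $y>0$, if $\lambda I(y)<(1-\delta_K)\log2$ then $\min U\le\lambda e^{-y}N+o(N)$ with high probability. Let $g=2^{-K/3}$, let $y$ be the largest number in $(0,\beta]$ with $\lambda I(y)\le\log2-g$, and put $z=y/\beta\le 1$. We claim that
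$$
zF\ge\log2-g-\lambda(1-e^{-y}).
$$
If $\lambda I(y)=\log2-g$, this is the bound $F\ge-\beta\lambda e^{-y}$. Otherwise $y=\beta$, and we increase $\lambda$ to the value $\lambda'$ with $\lambda'I(\beta)=\log2-g$. By Jensen's inequality this lowers $F$ by at least $(\lambda'-\lambda)b$, so the claim for $\lambda'$ implies the claim for $\lambda$. By concentration of $\log\ZZ$, with high probability
\begin{equation}\label{Zlow}
\ZZ^z\ge\exp N\bigl(\log2-\lambda(1-e^{-y})-2g\bigr).
\end{equation}

(a) Let $\Gamma_d$ be the $\Gamma^{\otimes2}$-probability of distance $d$, and let $\mathrm{Ent}$ be the binary entropy. For $s\le1$, we have $\Gamma_d^s\le\ZZ^{-2s}\sum e^{-s\beta(U(\sigma)+U(\sigma'))}$, with the sum over pairs at distance $d$. The mean of this sum is at most
$$
\exp N\bigl(\log2+\mathrm{Ent}(d)-2\lambda(1-e^{-s\beta})+\lambda(1-e^{-s\beta})^2(1-d)^K\bigr).
$$
Let $\chi=\lambda(1-e^{-y})^2\le2\lambda I(y)<2$. Take $s=z$ and $s=z/2$, and use (\ref{Zlow}) and $\lambda(1-e^{-y/2})^2\ge\chi/4$. By Markov's inequality, $\Gamma_d$ is exponentially small if one of
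$$
\mathrm{Ent}(d)-\log2+\chi(1-d)^K+4g,\qquad\mathrm{Ent}(d)-\frac\chi4\bigl(1-(1-d)^K\bigr)+2g
$$
is at most $-\delta^2$. For $10^{-3}\le d\le1/2-\delta$, the first is at most $-2\delta^2+2(0.999)^K+4g\le-\delta^2$. If $\chi\le1/2$, the first also works for all $d\le10^{-3}$, so (a) holds and (b) is vacuous. From now on let $\chi>1/2$. For $\delta\le d\le10^{-3}$, the second is at most $d\log(e/d)-\min(1,Kd)/16+2g\le-\delta^2$. This proves (a).

(b) Fix $\sigma$, and call literals true or false according to $\sigma$. For $S\subset\{1,\ldots,N\}$ and $A\subset S$, let $T_1(A,S)$ be the number of clauses that have exactly one true literal, with this literal in $A$ and no other literal in $S$. Let $T_2(A,S)$ be the total number of false literals in $A$, over all clauses that have no true literal outside $S$. Put $M=4+4\beta^{-1}\log(1/\delta)$. Call $\sigma$ \emph{good} if
\begin{equation}\label{good}
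T_1(S,S)-T_2(S,S)>M|S|\quad\mbox{whenever }\delta N\le|S|\le2\delta N.
\end{equation}
Consider the planted formula in which the intensity of the clauses violated by $\sigma$ is multiplied by $e^{-y}$. The counts $T_1(S,S)$ and $T_2(S,S)$ involve disjoint sets of clauses. With $\theta=\min(y,1)/2$, the Poisson formula gives
$$
\log\e e^{\theta(T_2-T_1)}=\lambda K|S|\bigl(e^{-y}(e^\theta-1)-(1-e^{-\theta})+O(K\delta)\bigr)\le-\frac{K|S|}{20},
$$
because $e^{-y}\le e^{-2\theta}$ and $\lambda(1-e^{-\theta})^2\ge\chi/9>1/18$. Since $\theta M\le2+2\log(1/\delta)$ and $\binom N{|S|}\le(e/\delta)^{|S|}$, the planted probability that $\sigma$ is not good is at most $e^{-\delta N}$. Therefore
$$
\e\sum_{\sigma\ \mathrm{not\ good}}e^{-yU(\sigma)}\le\exp N\bigl(\log2-\lambda(1-e^{-y})-\delta\bigr).
$$
By (\ref{Zlow}) and subadditivity of $x\mapsto x^z$, with high probability all but an exponentially small $\Gamma$-mass of configurations are good.

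Let $\sigma$ be good. Start from $S=\emptyset$, and keep adding to $S$ nonempty sets $A\subset S^c$ with $|A|\le\delta N$ and
$$
T_1(A,S\cup A)-T_2(A,S\cup A)\le M|A|.
$$
Both counts are additive in the first argument. In the second argument $T_1$ is decreasing and $T_2$ is increasing. So $T_1(S,S)-T_2(S,S)\le M|S|$ at every stage, and by (\ref{good}) the process stops with $|S|<\delta N$.

Now let $\sigma'$ be within distance $\delta$ of $\sigma$. Let $A$ be the set of coordinates outside $S$ where they differ, and let $\sigma''$ be $\sigma'$ with $A$ flipped back. Each clause counted by $T_1(A,S\cup A)$ is violated by $\sigma'$ and not by $\sigma''$. Each clause violated by $\sigma''$ and not by $\sigma'$ contributes to $T_2(A,S\cup A)$. Thus $U(\sigma')\ge U(\sigma'')+M|A|$. The $\Gamma$-mass of such $\sigma'$ with $|A|=j$ is then at most $\binom Nje^{-\beta Mj}$, which is at most $e^{-j}$ when $j\ge e^{2-\beta M}N$. Since $ne^{2-\beta M}\le\delta$, part (b) follows by taking $\sigma=\sigma^1$.
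\end{proof}

\subsection*{The levels of the minimizer}

Let $m_l=\e(\eta(h)|\FF_l)$ and $q_l=\e(2m_l-1)^2$. The sequence $q_l$ is nondecreasing, and $\bar Q_2=(1+q_{\gamma^1\wedge\gamma^2})/4$. Fix $0<\eps<\min(1/2,1/(20\beta))$. Let $l_1$ be the last level with $q_l\le3\delta$, or $l_1=0$ if there is none, and let $l_2=\min(r,l_1+\lfloor\eps r\rfloor)$.

\begin{lemma}\label{Lrigid}
If $r$ is large enough and $l_2<r$, there is an $\FF_{l_2}$-measurable sign $\tau$ such that
\begin{equation}\label{rigid}
\p^t(\tau h\le L)\le C\delta\quad\mbox{for all }|t|\le2\beta.
\end{equation}
\end{lemma}

\begin{proof}
We use the interpolation of \cite{FL,PT}. At time $s\in[0,1]$, take a formula of density $s\alpha$. Attach to each variable $\sigma_i$ a Poisson number, with mean $(1-s)K\alpha$, of factors $1-b\I(\sigma_i=J)\prod_{j<K}\eta(h_j^\gamma)$, each with a fresh random sign $J$ and fresh sites. Together with $(v_\gamma)$, this defines a Gibbs average $\la\cdot\ra_s$ on pairs $(\sigma,\gamma)$. Let $Q_j$ be one half of the fraction of coordinates on which $\sigma^1,\ldots,\sigma^j$ all agree. Poisson differentiation in $s$ gives the well-known identity
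$$
\PP(\mu)-\frac1N\e\log\ZZ=\alpha\sum_{j\ge1}\frac{b^j}j\int_0^1\e\bigl\la Q_j^K-KQ_j\bar Q_j^{K-1}+(K-1)\bar Q_j^K\bigr\ra_s\,ds.
$$
The polynomial in the brackets is nonnegative on $[0,1]^2$ and vanishes only when $Q_j=\bar Q_j$.

The $\sigma$-marginal at time $s$ can be coupled with $\Gamma$ so that its density is at most $e^{C_*(1-s)N}$ with high probability, since each missing clause and each added factor lies in $[e^{-\beta},1]$. So there is $s_0<1$, independent of $r$, such that (a) and (b) of Lemma \ref{LGibbs} hold for $s\ge s_0$ with probability tending to one as $N\to\infty$. Because $\PP(\mu)\to F$, for each $r$ we can choose $N$ and $s\ge s_0$ so that $Q_2-\bar Q_2$ and $Q_n-\bar Q_n$ tend to zero in probability as $r\to\infty$. The law of the shape does not depend on $N$ or $s$. Hence, outside a set of shapes of probability $o(1)$:
\begin{itemize}
\item each $q_{\gamma^a\wedge\gamma^{a'}}$ is at most $3\delta$ or at least $1-3\delta$;
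\item if all of them are at least $1-3\delta$, then $\bar Q_n\ge1/2-2\delta$.
\end{itemize}
Every level has probability $1/(r+1)$, so the first statement gives $q_l\ge1-3\delta$ for $l=l_1+\lfloor\eps r/2\rfloor$. By (\ref{shape}), the shapes with all $\gamma^a\wedge\gamma^{a'}\in[l,l_2]$ have probability at least $(\eps/3)^{n-1}$. So one of them has $\bar Q_n\ge1/2-2\delta$. For this shape, H\"older's inequality gives $\bar Q_n\le\e m_{l_2}^n$. By symmetry, $\e(m_{l_2}^n+(1-m_{l_2})^n)\ge1-4\delta$. It follows that the event
$$
E=\{\min(m_{l_2},1-m_{l_2})>1/n\}
$$
has $\p(E)\le C\delta$. Let $\tau$ be the sign of $2m_{l_2}-1$. Given $\FF_{l_2}$, the density of $\p^t$ is at most $e^{2\beta}$. Outside $E$, Markov's inequality applied to $\eta(-\tau h)$ gives
$$
\p^t(\tau h\le L\,|\,\FF_{l_2})\le2e^{L+2\beta}/n\le\delta.
$$

It remains to bound $\p^t(E)$. Scale the weight $G$ that defines $\p^t$ so that $e^{-2\beta}\le G\le1$ and $G$ is at least one of $\eta(h)$, $\eta(-h)$. If $l_1=0$, the density (\ref{dens}) on $\FF_{l_2}$ is at most $e^{2\beta\eps}$ and we are done. Otherwise $q_{l_1}\le3\delta$, so $D=\{1/4\le m_{l_1}\le3/4\}$ has $\p(D^c)\le12\delta$. Let $\hat G=G$ on $D$ and $\hat G=1$ on $D^c$. With $\zeta=\zeta_{l_1+1}$, the recursion (\ref{rec}) for $\hat G$ satisfies
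$$
\hat X_{l_1}\ge\zeta^{-1}\log\e(\hat G^\zeta|\FF_{l_1})\ge-\zeta^{-1}\log4.
$$
The same lower bound then holds at all earlier levels, and $-2\beta\le\hat X_l\le0$ at every level. So the density of $\p_{\hat G}$ on $\FF_{l_2}$ is at most $4e^{2\beta\eps}\le5$. Finally, $\p^t$ is the tilt of $\p_{\hat G}$ by $G/\hat G$, which is at most $1$ and equals $1$ on $D$. By Lemma \ref{Ltilt}(iii), $\p^t(E)\le5\p(E)+5\p(D^c)\le C\delta$.
\end{proof}

\subsection*{Removing the levels after $l_2$}

Index the clauses of the cavity site by $k$, and let $a_k\in[0,\beta]$ be minus the logarithm of the weight of clause $k$. Then $h=\sum_k\pm a_k$. Let $h^{(k)}$ be this sum without the $k$th term.

Suppose that (\ref{rigid}) holds. Let $\xi_k\ge0$ be a fixed function of the inputs of clause $k$, with mean at most $x$ under every elementary measure. We claim that, for $|t|\le\beta$,
\begin{equation}\label{three}
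\begin{gathered}
\e^t\sum_k\xi_k\le2K^2\alpha x,\qquad\e^t\sum_{k\ne k'}\xi_k\xi_{k'}\le2(K^2\alpha x)^2,\\
\e^t\sum_k\xi_k\I(|h^{(k)}|<L)\le C\delta K^2\alpha x.
\end{gathered}
\end{equation}
The first two bounds follow from (\ref{dom}). For the third, use the Mecke formula to single out one clause, say a factor of $Z_+$. The other clauses form an independent copy $Z'_\pm$ of $Z_\pm$, and the total weight is $e^tZ'_+f(h_1,\ldots,h_{K-1})+Z'_-$. It lies between the maximum and the sum of the $K$ weights
$$
e^{t-\beta}Z'_++Z'_-,\qquad(e^tZ'_++Z'_-)f(h_j)\quad(j<K).
$$
Under each of the corresponding tilts, the clause has an elementary law and is independent of the rest. Since $T\mu=\mu$, the field of the rest is distributed as $h$ under $\p^{t'}$ for some $|t'|\le2\beta$. So Lemma \ref{Ltilt}(ii) and (\ref{rigid}) give the third bound.

\begin{lemma}\label{Linner}
If $r$ is large enough, the field $h$ is $\FF_{l_2}$-measurable.
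\end{lemma}

\begin{proof}
We may assume that $l_2<r$. Define
$$
\rho(h,\bar h)=\min\Bigl(1,\Bigl|\int_{\bar h}^h\min(1,e^{\beta-|x|})\,dx\Bigr|\Bigr),\qquad
\Delta=\min_{\bar h}\,(\e+\e^{-\beta})\,\rho(h,\bar h),
$$
with the minimum over $\FF_{l_2}$-measurable $\bar h\in[-\infty,\infty]$. The density of $\p^{-\beta}$ is a function of the states $S_0,\ldots,S_r$, so $\Delta$ depends only on the law of the site. Taking $\bar h=\tau\cdot\infty$ in (\ref{rigid}) shows that $\Delta\le C\delta$.

Give each input of the cavity site its optimal $\bar h$. Compute $\bar a_k$, $\bar h$ and $\bar h^{(k)}$ from these fields, and put $\xi_k=\min(1,|a_k-\bar a_k|)$. To bound $\xi_k$, replace the inputs one at a time. When $h_j$ is replaced, let $u$ be the product of $\eta$ over the other $K-2$ current inputs. Both $\eta'(x)$ and the derivative of $-\log(1-bu\eta(x))$ are at most $\min(1,e^{\beta-|x|})$. If $u\le1/2$, the second derivative in this pair is also at most $2u\eta'(x)$. In either case the change in $a_k$, truncated at $1$, is at most $2u\rho(h_j,\bar h_j)$. For an input with law $\p$, we have $\e\eta(h)=1/2$ and $\e\eta(\bar h)\le1/2+\Delta$. Hence $\xi_k$ has mean at most
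$$
x=2K\Delta(1/2+\Delta)^{K-3}\le CK2^{-K}\Delta
$$
under every elementary measure.

For the cavity field we always have $\rho(h,\bar h)\le\sum_k\xi_k$. Suppose that for some $k$ we have $|h^{(k)}|\ge L$ and $\sum_{k'\ne k}\xi_{k'}<1$. Then $h$ and $\bar h$ have the same sign and modulus at least $L-\beta-1$, so $\rho(h,\bar h)\le\delta\sum_k\xi_k$. Thus, in all cases,
$$
\rho(h,\bar h)\le\sum_k\xi_k\Bigl(\delta+\I(|h^{(k)}|<L)+\sum_{k'\ne k}\xi_{k'}\Bigr).
$$
The cavity site has law $\mu$ and $\bar h$ is $\FF_{l_2}$-measurable. By (\ref{three}),
$$
\Delta\le CK^3\lambda\delta\Delta+C(K^3\lambda\Delta)^2\le\Delta/2,
$$
where we used $\Delta\le C\delta$ and $\lambda^2\delta\le2^{-8cK}$. So $\Delta=0$.
\end{proof}

\subsection*{Removing the levels up to $l_1$}

Put $\zeta=\zeta_{l_1+1}$, and let $\pi$ be the conditional law of $h$ given $\FF_{l_1}$. This is a survey. Since $T\mu=\mu$, the field $h$ is bounded given $\FF_0$.

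A \emph{test} is a functional $R(\pi)=\pi(\omega\varphi)/\pi(\omega)$ of the following form. The function $\varphi(h)$ is $1$-Lipschitz and bounded by $1$, and $\omega=\omega(\eta(h),\eta(-h))$, where $\omega:(0,\infty)^2\to(0,\infty)$ is nondecreasing in each argument and homogeneous of degree $\zeta$. Given $\FF_0$, let $\nu$ be the sum of the laws of $\pi$ under $\p$ and $\p^{-\beta}$. Define
$$
V=\e\sup_R\iint\bigl(R(\pi)-R(\pi')\bigr)^2\,d\nu(\pi)\,d\nu(\pi').
$$
The supremum can be restricted to a countable family, and $V\le16$ depends only on the law of the site.

\begin{lemma}\label{Louter}
If $r$ is large enough, then $V\le C_*\eps^2$.
\end{lemma}

\begin{proof}
If $l_1=0$ then $V=0$, so assume that $q_{l_1}\le3\delta$. We compute $V$ on the cavity site. Let $\e'$ integrate the input fields against their surveys. By Lemmas \ref{Linner} and \ref{Ltilt}(iv), any test of the cavity survey differs by at most $C\eps\beta(d_++d_-)$ from
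$$
\tilde R=\frac{\e'\,\omega(Z_+,Z_-)\,\varphi(\log(Z_+/Z_-))}{\e'\,\omega(Z_+,Z_-)}.
$$

First consider $\tilde R$ as a function of a single input survey $\pi_j$, say in a clause of $Z_+$. Let $u$ be the product of $\eta$ over the other $K-2$ inputs of this clause, and let $p=\e'u$. We claim that
\begin{equation}\label{infl}
\tilde R=\mathrm{const}+6p\,R_j(\pi_j),
\end{equation}
where the constant and the test $R_j$ depend only on the other surveys. Indeed, $\tilde R=\pi_j(\omega_*\varphi_*)/\pi_j(\omega_*)$. Here $\omega_*(h_j)$ is the integral of $\omega(Z_+,Z_-)$ over the other fields, and $\varphi_*(h_j)$ is the corresponding weighted average of $\varphi$. Both $Z_+$ and $Z_-$ are linear in $(\eta(h_j),\eta(-h_j))$ with nonnegative coefficients, so $\omega_*$ has the form required of a test.

Let $\omega_0$ be the value of $\omega(Z_+,Z_-)$ with the clause removed. It is independent of $u$ under $\e'$, and $(1-u)\omega_0\le\omega(Z_+,Z_-)\le\omega_0$. So the weighted law of the other fields is within $p$ in total variation of the law weighted by $\omega_0$, and the weighted mean of $u$ is at most $\min(1,p/(1-p))\le2p$. Removing the clause changes $\varphi$ by at most $\min(2,-\log(1-u))\le3u$. Hence $\varphi_*$ is within $5p$ of a constant. The derivative of $\log Z_+$ in $h_j$ is at most $u$ in absolute value, and so are those of $\varphi$ and $\log\omega$. Hence $|\varphi_*'|\le3\cdot2p$. This proves (\ref{infl}).

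Next, given $\FF_0$, let $P_k$ and $P'_k$ be the untilted and the tilted law of the surveys of clause $k$. Their sum is at most twice the sum of the elementary measures. Let $x,x'$ be two values of these surveys, with those of the other clauses fixed. Pass from $x$ to $x'$ one input at a time, and apply (\ref{infl}) and the Cauchy--Schwarz inequality. This gives
$$
\iint\bigl(\tilde R(x)-\tilde R(x')\bigr)^2\,d(P_k+P'_k)(x)\,d(P_k+P'_k)(x')\le w_k,
\qquad\e w_k\le CK^4\,3^{-K}V,
$$
where $w_k$ depends only on the $\FF_0$-data of clause $k$, and not on the test. To see the bound on $\e w_k$, note that there are $K^2$ pairs of elementary measures. For each pair, at least $K-4$ of the inputs that define $p$ have law $\p$. Each of them contributes the factor $\e m_{l_1}^2=(1+q_{l_1})/4\le1/3$ to the mean of $p^2$.

Under $\p_\pm$ the clauses are independent given $\FF_0$. By the Efron--Stein inequality, the conditional variance of $\tilde R$ under either measure is at most $\sum_kw_k$. Let $t_k\le1$ be the total variation distance between $P_k$ and $P'_k$. By Lemma \ref{Ltilt}(iii), $\e t_k\le2^{1-K}$. Switching clause $k$ between $P_k$ and $P_k'$ changes the conditional mean of $\tilde R$ by at most $(2t_kw_k)^{1/2}$. So the squared difference of the conditional means under $\p_+$ and $\p_-$ is at most $2\sum_kt_k\sum_kw_k$. Using (\ref{dom}) and $T\mu=\mu$, and averaging over $\FF_0$, we obtain
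$$
V\le CK\alpha(1+2K\lambda)K^43^{-K}V+C_*\eps^2 .
$$
The coefficient of $V$ is at most $CK^6\,4^{cK}(2/3)^K\le1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
Here and below, $o(1)$ refers to $r\to\infty$ followed by $\eps\to0$, with $\beta$ fixed. By Jensen's inequality at the levels up to $l_1$, and by Lemmas \ref{Linner} and \ref{Ltilt}(iv),
$$
\LL(Z_++Z_-)\ge\e X_{l_1}\ge\zeta^{-1}\,\e\log\e'(Z_++Z_-)^\zeta-o(1).
$$
For the clause term, put $Y=\zeta^{-1}\log\e'Z_c^\zeta$, so that $|X_{l_1}-Y|\le\eps\beta^2$. The function $(1-Z_c^\zeta)/\zeta$ takes values in $[0,\beta]$ and is $1$-Lipschitz in each field, and $Y$ is an $e^\beta$-Lipschitz function of its $\e'$-average. By the Efron--Stein inequality, using tests with $\omega(x,x')=(x+x')^\zeta$, we get $\e\Var(Y|\FF_0)\le C_*V=o(1)$. For $l\le l_1$ we have $\e(X_{l_1}|\FF_l)\le X_l\le\log\e(e^{X_{l_1}}|\FF_l)$. Therefore
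\begin{equation}\label{flat}
\max_{l\le l_1}|X_l-\e(Y|\FF_0)|=o(1)\quad\mbox{in probability}.
\end{equation}
These variables are bounded, so $\LL(Z_c)=\e Y+o(1)$. Altogether,
\begin{equation}\label{final}
F\le\PP_1(\zeta,\pi)\le\PP(\mu)+o(1)=F+o(1).
\end{equation}
\end{proof}

\subsection*{Zero temperature}

\begin{proof}[Proof of Theorem \ref{Th2}]
The elementary bounds $-\beta\min U\le\log\ZZ\le N\log2-\beta\min U$ show that $e=e(\alpha)$ exists and $0\le F+\beta e\le\log2$. For a clause with inputs $h_j$ and weight $e^{-a}$, let $\hat a$ be the number $\min_jh_j/\beta$ clipped to $[0,1]$. The weight lies between $\max(e^{-\beta},\max_j\eta(-h_j))$ and $e^{-\beta}+\sum_j\eta(-h_j)$, so
\begin{equation}\label{trop}
|a-\beta\hat a|\le\log(K+1).
\end{equation}
Given $y$ and $p$, take $\zeta=y/\beta$ and the survey with masses $p_\pm$ at $\pm\infty$ and the remaining mass at $0$. By (\ref{trop}), $\PP_1/\beta\to-\Phi(y,p)$ as $\beta\to\infty$, so $e\ge\sup\Phi$. If $e=0$, then $p_\pm=0$ gives equality. Assume now that $e>0$ and that $\beta$ is large. In this proof, $O(\cdot)$ is uniform in $\beta$.

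We first exclude the case that $l_2=r$ along a sequence with $r\to\infty$ and then $\eps\to0$. In that case $\zeta\ge1-\eps$ and $q_{l_1}\le3\delta$. Let $\psi_j=-\LL(f(h_1,\ldots,h_j))$. The argument for (\ref{flat}), together with $\zeta\to1$, gives
$$
\psi_j=-\e\log\Bigl(1-b\prod_{i\le j}m^{(i)}\Bigr)+o(1),
$$
where the $m^{(i)}$ are independent copies of $m_{l_1}$. Since $\p(m_{l_1}>3/4)\le12\delta$, we get
$$
\psi_{K-1}\le\log4+(12\delta)^{K-2}\psi_1+o(1).
$$
On the cavity site $f(h)\ge Z_-/(Z_++Z_-)$, so
$$
\psi_1\le\LL(Z_++Z_-)-\LL(Z_-)\le\log2+K\alpha\psi_{K-1}/2.
$$
Because $K\alpha(12\delta)^{K-2}\le1$, these two bounds give $\psi_{K-1}\le5$. Then $\PP(\mu)\ge\LL(Z_-)\ge-3K\alpha$. This contradicts $F\le\log2-\beta e$ for large $\beta$. So we may assume that (\ref{rigid}) holds.

Next we show that $h/\beta$ is close to an integer whenever $|h|<\beta$. Let $\iota(h)=\I(|h|<\beta)\,\mathrm{dist}(h/\beta,\mathbb Z)$ and $D=(\e+\e^{-\beta})\iota(h)$. For clause $k$ of the cavity site, with inputs $h_j$,
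$$
\xi_k:=\mathrm{dist}(\hat a_k,\mathbb Z)\le\sum_j\iota(h_j)\prod_{i\ne j}\I(h_i>0).
$$
By symmetry, $\xi_k$ has mean at most $CK2^{-K}D$ under every elementary measure. By (\ref{trop}), the cavity field satisfies
$$
\iota(h)\le\sum_k\xi_k\I(|h^{(k)}|<L)+\frac{(d_++d_-)\log(K+1)}\beta .
$$
So (\ref{three}) gives $D\le D/2+O(1/\beta)$, that is, $D=O(1/\beta)$.

Finally, let $\theta=\beta^{-1/2}$, $y=\zeta\beta$ and $p_\pm=\pi(\pm h>\theta\beta)$. For each clause, let $w$ be the indicator that all its inputs exceed $\theta\beta$. Then
$$
w-\theta-\theta^{-1}\sum_j\iota(h_j)\le\hat a\le w+\theta.
$$
The upper bound and (\ref{trop}) give
$$
\frac1{\zeta\beta}\,\e\log\e'(Z_++Z_-)^\zeta\ge\frac1y\,\e\log\e'e^{-y\min(W_+,W_-)}-O(\theta).
$$
For the clause term, let $\tilde\e$ be the expectation with density $Z_c^\zeta/\e'Z_c^\zeta$. By (\ref{dens}), (\ref{flat}) and Lemma \ref{Ltilt}(iv), this measure is within $o(1)$ in total variation of $\p_{Z_c}$. By Lemma \ref{Ltilt}(ii), it follows that $\tilde\e\sum_j\iota(h_j)\le K^2D+o(1)$. Jensen's inequality and the lower bound on $\hat a$ now give
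$$
\frac1y\,\e\log\e'e^{-yw}-\frac1{\zeta\beta}\,\e\log\e'Z_c^\zeta\ge\tilde\e\Bigl(\frac a\beta-w\Bigr)\ge-O(\theta)-o(1).
$$
Since $\e'e^{-yw}=1-(1-e^{-y})\prod_{j\le K}p_j$, we conclude that
$$
\PP_1(\zeta,\pi)/\beta\ge-\Phi(y,p)-O(\theta)-o(1).
$$
By (\ref{final}), $-F/\beta\le\sup\Phi+O(\beta^{-1/2})$. Letting $\beta\to\infty$ gives $e\le\sup\Phi$.
\end{proof}

\section{Some comments}\label{SecC}

The one-step formula is not expected to hold for all $\alpha$. For random regular NAE-sat, Bartha, Sun and Zhang \cite{BSZ} showed that the one-step formula for the ground state energy breaks down at a density of order $4^K/K^3$. For the $K$-sat model, the correction of order $\sqrt\alpha$ to $e(\alpha)$ as $\alpha\to\infty$ is the ground state energy of a mixed $p$-spin model \cite{P16}, and such models have infinitely many steps of replica symmetry breaking at zero temperature \cite{ACZ}. It is natural to conjecture that our theorems hold for every $c<1$. We did not optimize $c$, but reaching that range would require sharper forms of Lemmas \ref{LGibbs} and \ref{Linner}.

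Our results are variational. We do not prove that the optimal survey is unique, and we do not treat small $K$. Also, in the satisfiable phase the limit $\beta\to\infty$ in Theorem \ref{Th1} gives the exponential growth rate of the number of assignments that violate at most $\eps N$ clauses, as $\eps\downarrow0$. We have not shown that this equals the growth rate of the number of exact solutions.

\end{document}
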